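# Torsion of every order in the homology of ordered configuration spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\Sigma$ be an orientable surface of finite type and positive genus. We prove that every finite abelian group embeds in the integral homology of the pure braid group of $\Sigma$ on $n$ strands, for all large $n$. The torsion classes can be placed on a graph, which disproves the conjecture that ordered configuration spaces of graphs have torsion-free homology. For every closed oriented smooth manifold of total Betti number at least five, we obtain all finite abelian $p$-groups, for all but finitely many primes $p$.

## 1. Introduction

Let $F_n(X)\subset X^n$ be the space of $n$ distinct labelled points in $X$. In the basic cases where its integral homology has been computed, there is little or no torsion.

- The homology is free for $X=\mathbb R^d$ [2, 8] and for punctured planes [14]. For spheres there is only $2$-torsion [10].
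- Chen [6] computed the cohomology ring of the orbit configuration spaces of the standard, non-free action of $(\mathbb Z/k)^\ell$ on $\mathbb C^\ell$. It is again free abelian.
- The homology is free for trees with loops [7]. A folklore conjecture asserts the same for every finite graph [11, Conjecture 1.7]. It is recorded as open, with no torsion known, in [1].

For orientable surfaces of positive genus there are rational models [13, 16], but to our knowledge no integral torsion was known.

More is known about *unordered* configurations. Odd torsion was found for surfaces with one boundary component by Bianchi and Stavrou [3], and for the closed torus by Idrissi and Roca i Lucio [12]. An [1] found torsion of every order for graphs. These results concern primes $p\le n$, so the transfer does not carry them to $F_n(X)$.

We show that the ordered spaces have torsion of every order.

**Theorem A.** *Let $\Sigma$ be a closed oriented surface of genus $g\ge1$ with finitely many points, possibly none, removed. Let $m\ge2$, $q>m^2$ and $n\ge 2q+(g+1)m$. Then $H_{q+gm}(F_n(\Sigma);\mathbb Z)$ contains a subgroup isomorphic to*
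$$(\mathbb Z/m)^{2^{\lfloor q/2\rfloor}}.$$

These spaces are aspherical [9], so this is a theorem about the homology of pure surface braid groups. With the results quoted above, it shows that a connected orientable surface of finite type has torsion-free $H_*(F_n)$ for all $n$ if and only if it embeds in the plane.

Let $\Gamma_N$ be the $N\times N$ square grid on the torus. Let $\mathsf M_{n,a}$ be the chessboard complex, whose simplices are the matchings of the complete bipartite graph $K_{n,a}$.

**Theorem B.**

1. *Let $m\ge2$, $q>m^2$ and $n\ge 2q+2m$. For all large $N$, the group $H_{q+m}(F_n(\Gamma_N);\mathbb Z)$ contains $(\mathbb Z/m)^{2^{\lfloor q/2\rfloor}}$.*
2. *The group $\widetilde H_{i-1}(\mathsf M_{n,a};\mathbb Z)$ is a direct summand of $H_i(F_n(K_{a,2n});\mathbb Z)$. In particular, $H_3(F_5(K_{5,10});\mathbb Z)$ has a summand $\mathbb Z/3$.*

**Theorem C.** *Let $M$ be a closed connected oriented smooth $d$-manifold with $\sum_i b_i(M)\ge5$. For all but finitely many primes $p$, every finite abelian $p$-group embeds in $H_*(F_n(M);\mathbb Z)$ for all large $n$. If $d$ is even, this holds for every odd $p$ such that $H_*(M;\mathbb Z)$ has no $p$-torsion.*

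Some hypothesis is necessary, since only finitely many primes occur for a rational homology sphere. Section 8 explains this and gives consequences for orbit configuration spaces.

**The method.** On a surface, let $m$ particles run along parallel curves around each handle, let $m$ particles stand still, and let $q$ pairs of particles orbit each other. This defines a torus in the configuration space. A geometric relation and an argument with Young diagrams show that its homology class has finite order when $q>m^2$ (Sections 3 and 4). An explicit mod $m$ cocycle takes the value $\pm1$ on it for every $q$ (Section 5). The cocycle is closed because certain sums have exactly $m$ equal terms. A similar cancellation produces An's unordered classes [1].

## 2. Conventions

For a finite set $S$ of *labels*, let $\Delta_S\subset X^S$ be the union of the diagonals, and put $F_S(X)=X^S\setminus\Delta_S$. Chains are singular chains with coefficients in a commutative ring $R$.

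The Eilenberg–Zilber cross product makes
$$\mathcal A(X)=\bigoplus_S C_*(X^S)$$
an associative, graded-commutative differential algebra. The product of two chains whose label sets overlap is defined to be zero.

The *support* of a chain $c$ is the union of the images of its simplices. Its *footprint* $|c|\subset X$ is the union of the coordinate projections of its support.

A product of chains in configuration spaces lies in a configuration space if the footprints are pairwise disjoint. In such a product of cycles we may replace one factor by a homologous cycle, provided the homology lies in the configuration space and its footprint misses the other factors. We write $\sim$ for "homologous in the configuration space".

Let $B$ be a ball in an oriented $d$-manifold, $d\ge2$. The *orbiting pair*
$$t_{xy}\in H_{d-1}(F_{\{x,y\}}(B))$$
is the boundary of the orientation generator of $H_d(B^2,F_2(B))$. It satisfies $t_{yx}=(-1)^dt_{xy}$.

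Suppose $z$ is a cycle in a configuration space and $P$ is a connected open set missing $|z|$. We form $z\,t_{x_1y_1}\cdots t_{x_qy_q}$ by placing the pairs in disjoint small balls in $P$. Its homology class does not depend on the balls, because the pairs can be slid through $P$ one at a time.

## 3. The crossing relation

In this section $X$ is any metric space. Let $a,b$ be finely subdivided cycles in $X$, carrying different labels. Let $a^b$ be the sum of the terms of $a$ whose simplices meet $|b|$, and define $b^a$ in the same way.

Since $\partial a^b=-\partial(a-a^b)$, the cycle $\partial a^b$ misses $|b|$. Likewise $\partial b^a$ misses $|a|$. Hence the *crossing cycle*
$$c(a,b)=\partial(a^b\,b^a)$$
lies in $F_2(X)$. Its footprint is close to $|a|\cap|b|$.

The chains $(a-a^b)b^a$ and $ab-a^bb^a$ also lie in $F_2(X)$. Taking their boundaries gives
$$a\,\partial b^a\sim(-1)^{\dim a}c(a,b)\quad\text{within } |a|\cup|b^a|, \tag{1}$$
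$$c(a,b)\sim0\quad\text{within } |a|\cup|b|. \tag{2}$$

**Lemma 1.** *Let $z$ be a cycle in $F_S(X)$. Let $a_1,\dots,a_r$ be $k$-cycles in $X$, and let $b_1,\dots,b_r$ be cycles in $X$ of a common dimension. Give these $2r$ cycles distinct new labels. Assume:*

- *(a) $|z|,|a_1|,\dots,|a_r|$ are pairwise disjoint;*
- *(b) $|a_i|\cap|b_j|\cap|b_{j'}|=\emptyset$ whenever $j\ne j'$;*
- *(c) no configuration in the support of $z$ meets all of $|b_1|,\dots,|b_r|$.*

*Then, after sufficiently fine subdivision,*
$$\sum_{\tau\in\mathfrak S_r}\operatorname{sgn}(\tau)^k\; z\;c(a_{\tau 1},b_1)\cdots c(a_{\tau r},b_r)\sim0 .$$

*Proof.* By compactness, choose $\eta>0$ with the following properties.

- The closed $r\eta$-neighbourhoods of the sets in (a) are disjoint.
- The $\eta$-neighbourhood of $|a_i|\cap|b_j|$ misses $|b_{j'}|$ for $j'\neq j$.
- No configuration in the support of $z$ comes within $r\eta$ of every $|b_j|$.

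Subdivide the $a_i$ and $b_j$ into simplices of diameter less than $\eta$. Put
$$\mu_{ij}=\partial b_j^{a_i},\qquad \mu_j=\sum_i\mu_{ij},\qquad Z=z\,a_1\cdots a_r\,\mu_1\cdots\mu_r .$$
The factors of $Z$ have disjoint footprints, so $Z$ is a cycle in the configuration space. We compute its class in two ways.

*First computation.* Expand $Z$ as the sum, over maps $\tau:\{1,\dots,r\}\to\{1,\dots,r\}$, of the terms
$$z\,a_1\cdots a_r\,\mu_{\tau1,1}\cdots\mu_{\tau r,r}.$$

Suppose $\tau j=\tau j'=i$ with $j\ne j'$. By (1), replace $a_i\mu_{ij}$ by $\pm c(a_i,b_j)$. The factor $\mu_{ij'}$ bounds $b_{j'}^{a_i}$, whose footprint now misses all the other factors. So this term is null-homologous.

If $\tau$ is a permutation, then $a_1\cdots a_r=\operatorname{sgn}(\tau)^ka_{\tau1}\cdots a_{\tau r}$. Apply (1) to each product $a_{\tau j}\mu_{\tau j,j}$. The remaining signs do not depend on $\tau$. Thus $Z$ is homologous, up to sign, to the sum in the statement.

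*Second computation.* We construct cycles $z=z_0,z_1,\dots,z_r$ in configuration spaces such that
$$Z\sim\pm z_h\,a_1\cdots a_r\,\mu_{h+1}\cdots\mu_r . \tag{3}$$
Every configuration in the support of $z_h$ will have the form $(\xi,p_1,\dots,p_h)$, where $\xi$ is in the support of $z$, and $p_j\in|b_j|$ is within $j\eta$ of a point of $\xi$.

Given $z_h$, let $b'$ be the sum of the terms of $b_{h+1}$ whose simplices meet $|z_h|$. It lies within $(h+1)\eta$ of $|z|$, and $\partial b'$ misses $|z_h|$. The chain
$$b_{h+1}-b'-\sum_i b_{h+1}^{a_i}$$
misses $|z_h|$, all $|a_i|$, and all $|\mu_j|$ with $j>h+1$. We may therefore replace $\mu_{h+1}$ in (3) by $-\partial b'$.

Now $z_h\,\partial b'=\pm\partial(z_hb')$. Subdivide $z_hb'$ until every coordinate of every simplex has diameter less than $\eta/2$. Let $w$ be the sum of the terms whose simplices meet a diagonal, and put $z_{h+1}=\partial w$.

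The other terms lie in the configuration space. They give a homology $z_h\,\partial b'\sim\pm z_{h+1}$ whose footprint is within $(h+1)\eta$ of $|z|$. This proves (3) for $h+1$. On the support of $w$, the new point is within $\eta$ of an earlier point, so $z_{h+1}$ has the required support.

By the choice of $\eta$, the support of $z_r$ is empty. Hence $Z\sim0$. ∎

## 4. Products of many orbiting pairs are torsion

Let $M$ be an oriented $d$-manifold with $d\ge2$. Let $z$ be a cycle in $F_S(M)$, and let $P$ be a component of $M\setminus|z|$.

A *$(k,r)$-net* for $(z,P)$ consists of $k$-cycles $a_1,\dots,a_r$ in $P$ and $(d-k)$-cycles $b_1,\dots,b_r$ in $M$ such that:

- conditions (a), (b), (c) of Lemma 1 hold;
- the footprints $|a_i|$ and $|b_j|$ are nowhere dense;
- each $|a_i|\cap|b_j|$ is finite, and each intersection number $a_i\cdot b_j$ equals $1$.

**Proposition 2.** *Let $q>(r-1)^2$. There is an integer $E\neq0$, depending only on $q$ and $r$, with the following property. Suppose that either*

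- *$d$ is even and $(z,P)$ has a $(k,r)$-net; or*
- *$(z,P)$ has a $(k,r)$-net and a $(k',r)$-net, with $k$ even and $k'$ odd.*

*Then $E\cdot z\,t_{x_1y_1}\cdots t_{x_qy_q}\sim0$, the pairs being placed in $P$.*

*Proof.* Define a linear map $\Theta$ from $\mathbb Z\mathfrak S_q$ to the homology of the configuration space by
$$\Theta(\sigma)=z\,t_{x_{\sigma1}y_1}\cdots t_{x_{\sigma q}y_q}.$$

Fix $\sigma$ and a subset $J\subset\{1,\dots,q\}$ of size $r$. Place the pairs with index outside $J$ away from the net, and absorb them into $z$. Conditions (a)–(c) persist. Give the $a$'s the labels $x_{\sigma j}$ and the $b$'s the labels $y_j$, for $j\in J$.

Each crossing cycle is a sum of cycles in small balls in $P$, one at each intersection point. Each summand represents the local intersection number times an orbiting pair, up to a sign depending only on $d$ and $k$. The local intersection numbers add up to $1$. Since the pairs can be slid through $P$, Lemma 1 gives
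$$\sum_{\tau\in\mathfrak S_J}\operatorname{sgn}(\tau)^{k}\,\Theta(\sigma\tau)=0. \tag{4}$$

Now exchange the roles of the labels $x$ and $y$. The factors $t$ have degree $d-1$, so
$$\prod_j t_{x_{\sigma j}y_{\tau j}}=\operatorname{sgn}(\tau)^{d-1}\prod_j t_{x_{\sigma\tau^{-1}j}y_j}.$$
We obtain
$$\sum_{\tau\in\mathfrak S_J}\operatorname{sgn}(\tau)^{k+d-1}\,\Theta(\sigma\tau)=0. \tag{5}$$

Under either hypothesis, both parities of the exponent occur. So $\Theta$ vanishes on all the elements
$$\sigma\sum_{\tau\in\mathfrak S_J}\tau\qquad\text{and}\qquad\sigma\sum_{\tau\in\mathfrak S_J}\operatorname{sgn}(\tau)\,\tau .$$
These elements span a two-sided ideal $\mathcal I\subset\mathbb Z\mathfrak S_q$.

A Young diagram with more than $(r-1)^2$ boxes has a row or a column of length at least $r$. The corresponding irreducible rational representation has a nonzero vector on which $\mathfrak S_r$ acts trivially or by sign. Thus $\mathcal I$ annihilates no irreducible representation, and $\mathcal I\otimes\mathbb Q=\mathbb Q\mathfrak S_q$. It follows that $\mathcal I$ contains a nonzero integer $E$, and $E\,\Theta(1)=0$. ∎

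## 5. A cocycle modulo $m$

Let $M$ be a closed connected oriented smooth $d$-manifold, and let $m\ge2$. Let $\Lambda=\mathbb Z$, or let $\Lambda$ be the $p$-adic integers $\mathbb Z_p$ with $m$ a power of $p$.

Suppose that $H_*(M;\Lambda)$ is free and has an *adapted basis*. This means a homogeneous basis
$$\alpha_0,\dots,\alpha_g,\quad\beta_0,\dots,\beta_g,\quad\gamma_1,\dots,\gamma_h$$
whose only nonzero intersection numbers, up to the order of the factors, are $\alpha_u\cdot\beta_u=1$ and $\gamma_v\cdot\gamma_v\in\Lambda^\times$. The classes $\gamma_v$ can occur only when $4\mid d$, and they have even dimension. Put
$$n_u=\begin{cases}m& d\text{ even},\\ 2& d\text{ odd and }\dim\beta_u\text{ odd},\\ 2m-2& d\text{ odd and }\dim\beta_u\text{ even}.\end{cases}$$

A *test cycle* is a product of cycles in $M$ with pairwise disjoint footprints. Modulo $m$, it consists of $n_u$ representatives of each $\alpha_u$ and one representative of each $\gamma_v$. We fix which label carries which class.

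Let $S$ consist of these labels and $2q$ additional ones. For a perfect matching $\pi$ of the additional labels, let $t_\pi$ be the corresponding product of orbiting pairs. Put $K=2^{\lfloor q/2\rfloor}$.

**Proposition 3.** *There are matchings $\pi_1,\dots,\pi_K$ and a homomorphism*
$$\Phi:H_*(F_S(M);\mathbb Z/m)\to(\mathbb Z/m)^K$$
*such that, for every test cycle $z$, the elements $\Phi(z\,t_{\pi_\nu})$ form a basis.*

*Proof.* Write $w[i]$ for a chain $w$ in $M$ carrying the label $i$, and $w[i,j]$ similarly for a chain in $M^2$. Let $\delta$ be the diagonal image in $M^2$ of a fundamental cycle of $M$.

**Step 1: residues.** In this step the coefficients are $\mathbb Z/m$. Poincaré–Lefschetz duality gives
$$H_{|S|d-e}(M^S,\Delta_S)\cong H^e(F_S(M)).$$
So a relative cycle $C$ can be paired with a homology class $\theta$ of $F_S(M)$. If $C$ is an absolute cycle, $\langle C,\theta\rangle$ is the intersection number in $M^S$.

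Suppose that $\partial C=\delta[i,j]\,C'+C''$. Here $C'$ is a relative cycle on the labels $S\setminus\{i,j\}$, and $C''$ is supported on the diagonals other than the $(i,j)$-diagonal. Then
$$\langle C,\,t_{ij}\,\theta\rangle=\pm\langle C',\theta\rangle \tag{6}$$
for every cycle $\theta$ on the remaining labels whose footprint misses the ball containing $t_{ij}$.

To see this, remove the other diagonals from $M^S$. What remains of the $(i,j)$-diagonal is a closed submanifold $D\cong F_{S\setminus j}(M)$ with complement $F_S(M)$. The class $t_{ij}\theta$ is the Leray tube around the class $\mathrm{pt}\times\theta$ of $D$. Under duality, the tube map is adjoint to the Borel–Moore boundary map, which sends $C$ to $[M]\times C'$. Finally, $\langle[M]\times C',\mathrm{pt}\times\theta\rangle=\pm\langle C',\theta\rangle$.

**Step 2: the relative cycle.** Now use coefficients $\Lambda$, and choose cycles representing the basis. By the Künneth formula for the diagonal, there is a $(d+1)$-chain $\omega$ in $M^2$ with
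$$\partial\omega=\delta-\sum_u(\pm\,\alpha_u\times\beta_u\pm\beta_u\times\alpha_u)-\sum_v\lambda_v\,\gamma_v\times\gamma_v,\qquad\lambda_v\in\Lambda. \tag{7}$$
This is a chain-level version of the generator in the models of [13, 16].

Colour the labels red and blue, in a way specified below. If $d$ is even, adjoin to $\mathcal A(M)$ an odd exterior variable $\varepsilon_i$, with $\partial\varepsilon_i=0$, for each red label $i$. If $d$ is odd, put $\varepsilon_i=1$. The resulting algebra is graded-commutative and free as a $\Lambda$-module. Define
$$w^{\rm red}=\sum_{i\text{ red}}\varepsilon_i\,w[i],\qquad w^{\rm blue}=\sum_{j\text{ blue}}w[j],\qquad \Omega=\sum_{i\text{ red},\ j\text{ blue}}\varepsilon_i\,\omega[i,j].$$
The element $\Omega$ is even, and each $\gamma_v^{\rm red}$ is odd.

Every term in these sums has square zero, since its labels would repeat. Hence, if such a sum $y$ is even, it has divided powers $y^{(e)}=y^e/e!$ in the algebra. Explicitly, $y^{(e)}$ is the sum of the products of $e$ distinct terms. Put
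$$\varphi(y)=\begin{cases}y& y\text{ odd},\\ y^{(m-1)}& y\text{ even}.\end{cases}$$
Then $y\,\varphi(y)$ equals $0$ in the first case and $m\,y^{(m)}$ in the second. Consequently the cycle
$$f=\prod_u\varphi(\beta_u^{\rm red})\,\varphi(\beta_u^{\rm blue})\ \prod_v\gamma_v^{\rm red}$$
is annihilated modulo $m$ by every $\beta_u^{\rm red}$, $\beta_u^{\rm blue}$ and $\gamma_v^{\rm red}$.

Each monomial of $\varphi(\beta_u^{\rm red})\varphi(\beta_u^{\rm blue})$ uses $n_u$ labels, with a fixed number of each colour. Colour the $n_u$ labels that carry $\alpha_u$ in a test cycle according to these numbers. Colour the labels that carry the $\gamma_v$ red. Colour $q$ of the additional labels red and the other $q$ blue. Define
$$C_q(S)=\Omega^{(q)}f .$$
Every nonzero monomial uses all the labels of $S$. After removing the common factor $\prod\varepsilon_i$, we may regard $C_q(S)$ as a chain in $M^S$.

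Since $\partial\Omega^{(q)}=(\partial\Omega)\,\Omega^{(q-1)}$, equation (7) gives
$$\partial C_q(S)\equiv\sum_{i\text{ red},\ j\text{ blue}}\pm\,\delta[i,j]\;C_{q-1}(S\setminus\{i,j\})\pmod m. \tag{8}$$
Here $C_{q-1}$ is given by the same formula on the smaller coloured set. In particular, $C_q(S)$ is a cycle of $(M^S,\Delta_S)$ modulo $m$.

**Step 3: evaluation.** If a pair of $\pi$ has both labels of the same colour, then (6) and (8) give $\langle C_q(S),z\,t_\pi\rangle=0$.

Otherwise, apply them once for each pair. This gives $\langle C_q(S),z\,t_\pi\rangle=\pm\langle f,z\rangle$, where $f$ is now formed on the labels of $z$. Exactly one monomial of $f$ has nonzero intersection number with $z$. It puts $\beta_u$ wherever $z$ has $\alpha_u$, and $\gamma_v$ wherever $z$ has $\gamma_v$. Its coefficient is $\pm1$. So the pairing is a unit in $\mathbb Z/m$.

Finally, divide the additional labels into $\lfloor q/2\rfloor$ quadruples, with one red–blue pair left over if $q$ is odd. On each quadruple $\{1,2,3,4\}$ make one of two choices:

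- use the pairs $12,34$, and colour $1,3$ red;
- use the pairs $13,24$, and colour $1,2$ red.

This gives $K$ matchings and $K$ colourings. A matching has only two-coloured pairs for its own colouring, and has a one-coloured pair for every other colouring. The matrix of pairings is therefore diagonal with unit entries. Let $\Phi$ be evaluation against these $K$ relative cycles. ∎

Proposition 3 remains valid if we multiply $z$ by further stationary points: compose $\Phi$ with the map that forgets them. We will also use the fact that a finite abelian group contains a copy of each of its quotients.

## 6. Surfaces and graphs

### Proof of Theorem A

Let $M$ be the closed surface containing $\Sigma$. Take the adapted basis consisting of $\alpha_0=\mathrm{pt}$, $\beta_0=[M]$, and standard curves $\alpha_u,\beta_u\subset\Sigma$ on the $g$ handles.

Let $z$ be the product of $m$ parallel copies of each of $\alpha_1,\dots,\alpha_g$ and $n-2q-gm\ge m$ stationary points. It is a test cycle multiplied by extra stationary points. Let $P$ be the component of $\Sigma\setminus|z|$ outside the thin annuli between parallel copies.

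Put $r=m+1$. Let $a_1,\dots,a_r$ be further parallel copies of $\alpha_1$, lying in $P$. Let $b_1,\dots,b_r$ be disjoint parallel copies of $\beta_1$. Choose them all to miss the stationary points and the curves on the other handles.

Only the $m$ particles on copies of $\alpha_1$ can meet the $b_j$, and each meets at most one at a time. Thus (c) holds, and we have a $(1,m+1)$-net in $\Sigma$.

By Proposition 2, the classes $z\,t_{\pi_\nu}\in H_{q+gm}(F_n(\Sigma);\mathbb Z)$ generate a finite group. Map them to $F_n(M)$ and apply Proposition 3. This shows that the finite group surjects onto $(\mathbb Z/m)^K$. ∎

### Proof of Theorem B(1)

We carry out the preceding construction, with $g=1$, inside $\Gamma_N\subset T^2$. The copies of $\alpha_1$ are rows and the copies of $\beta_1$ are columns. Lemma 1 applies directly to $X=\Gamma_N$. It remains to represent orbiting pairs in the grid and to slide them there.

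A *cross* at a vertex $v$ is the crossing cycle of the row and the column through $v$, with labels $x,y$. We orient it so that it represents $t_{xy}$ in a small disc of the torus. There are two types of cross, according to which label moves horizontally.

Let $v,v'$ be nearby vertices in different rows and different columns. There are two grid rectangles whose boundaries cross exactly at $v$ and $v'$. For example, if $v=(0,e')$ and $v'=(e,0)$ with $e,e'>0$, take
$$[-1,e]\times[-1,e']\qquad\text{and}\qquad[0,e+1]\times[0,e'+1].$$

By (2), a cross at $v$ is homologous in the grid, up to sign, to the cross of the other type at $v'$. The sign is $+$, because the homology lies in a disc of the torus, where $t_{xy}$ has infinite order.

In a $3\times3$ block of vertices, these moves connect all the vertices and include a cycle of length three. Hence all crosses of both types in the block are homologous, by homologies staying within one row or column of it. So crosses can be slid, and their types exchanged, along any grid path with a fixed small clearance from the other particles.

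The proof of Proposition 2 uses finitely many rows, columns, positions and slides. In each slide a single pair moves at positive distance from the other footprints. For all large $N$, these data can be approximated in $\Gamma_N$ with the required clearance. Relations (4) and (5) therefore hold in $F_n(\Gamma_N)$, and the classes $z\,t_{\pi_\nu}$ have finite order there.

Their images in $F_n(T^2)$ are the classes of Theorem A. So the finite group they generate surjects onto $(\mathbb Z/m)^K$. ∎

### Proof of Theorem B(2)

This argument is independent of the preceding ones. It uses a configuration space with sinks, as in [7].

Let $T$ be the graph with two vertices $v_0,v_1$ joined by $a$ edges. Let $Y'\subset T^n$ be the open set where no two coordinates equal the midpoint of the same edge. Let $Y\subset Y'$ be the union of the product cells in which no edge is repeated.

In each remaining cube, the complement of $Y'$ is a union of affine subspaces through the centre. Radial projection from the centres, in decreasing order of dimension, deformation retracts $Y'$ onto $Y$.

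The graph $K_{a,2n}$ is obtained from $n$ copies of $T$ by identifying corresponding midpoints. Placing the $j$-th particle in the $j$-th copy defines a map $Y\to F_n(K_{a,2n})$. Folding the copies onto $T$ defines a map $F_n(K_{a,2n})\to Y'$, since each midpoint has a single preimage. The composite is the inclusion. Hence $H_*(Y)$ is a direct summand of $H_*(F_n(K_{a,2n}))$.

Use the basis $v_0,\ v_1-v_0$ for the cellular $0$-chains of $T$. Every edge has boundary $v_1-v_0$. The cellular complex of $Y$ therefore splits according to the set of factors equal to $v_0$.

The summand with no such factor has a basis indexed by partial injections from particles to edges. It is the augmented chain complex of $\mathsf M_{n,a}$, shifted by one degree. Finally, $\widetilde H_2(\mathsf M_{5,5};\mathbb Z)\cong\mathbb Z/3$ [4, 15]. ∎

## 7. Manifolds of higher dimension

Triangulate $M$. All cycles in $M$ in this section are piecewise linear.

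**Lemma 4.** *Let $d\ge3$ and $R=\mathbb Z/p^N$. Consider a finite list of nonzero classes in $H_*(M;R)$, of dimensions at most $d/2$, in which distinct entries have intersection number zero. These classes have representatives with pairwise disjoint footprints.*

*Proof.* General position suffices except among classes of dimension $k=d/2\ge2$. We represent those one at a time.

Any nonzero $k$-dimensional class in a connected open subset of $M$ has a representative there of the following form. Its support is a $k$-dimensional polyhedron $Q$. Outside a subpolyhedron of smaller dimension, $Q$ is a connected oriented manifold $Q^\circ$, on which the cycle has multiplicity one.

To obtain this form, lift the coefficients to nonnegative integers and separate repeated simplices by perturbing their interiors. Then join the open simplices by thin oriented tubes. The isolated double points created in this process do not disconnect $Q^\circ$, because $k\ge2$.

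By duality, $H_k(M,M\setminus Q;R)\cong H^k(Q;R)$. The latter group is a quotient of $H_c^k(Q^\circ;R)=R$, and evaluation on the cycle shows that it equals $R$. Under this identification, the map from $H_k(M;R)$ is the intersection number with the cycle.

Apply the exact sequence of the pair to the disjoint union of the supports already constructed. The next class maps to zero, so it comes from their complement. That complement is connected, so the construction continues. ∎

### Proof of Theorem C

By Theorem A we may assume $d\ge3$. Let $p$ be an odd prime for which $H_*(M;\mathbb Z)$ has no $p$-torsion. Let $m=p^e$, $\Lambda=\mathbb Z_p$ and $R=\mathbb Z/p^N$, with $N\ge e$.

We first choose an adapted basis, independently of $N$. Let $s$ be the number of labels in a test cycle for this basis, and put $r=ds+1$.

**Even dimension.** Take a homogeneous basis of $H_{<d/2}(M;\Lambda)$ as $\alpha$'s, and its dual basis as $\beta$'s.

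If $d/2$ is odd, add a symplectic basis of the middle homology. If $d/2$ is even, the middle form is unimodular and symmetric. Such a form over $\mathbb Z_p$, with $p$ odd, is diagonalizable. If its rank is at least three, it splits off a hyperbolic plane. In that case use the hyperbolic plane as one pair $\alpha,\beta$ and diagonalize its complement. Otherwise diagonalize the whole form.

Since the total Betti number is at least five, some $\alpha_u$ has positive dimension. By Lemma 4, we can choose a test cycle $z$ over $R$ and $r$ further representatives $a_i$ of this $\alpha_u$, all with disjoint footprints. The complement $P=M\setminus|z|$ is connected, because the cycles have codimension at least two.

**Odd dimension.** By Poincaré duality, $\sum_{0<i<d/2}b_i(M)\ge2$. We want $\alpha$'s of positive dimension of both parities.

If both parities occur among the degrees $0<i<d/2$ with $b_i\ne0$, take a basis of $H_{<d/2}$ as $\alpha$'s and its dual as $\beta$'s. General position gives a test cycle $z$, and $r$ further disjoint representatives of an $\alpha$ of each parity. Again $P=M\setminus|z|$ is connected.

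Otherwise, let $k$ be the largest of those degrees, and take $0\ne x\in H^k(M;\mathbb Q)$. Then $x^2=0$. For odd $k$ this is graded commutativity. For even $k$, all rational cohomology above degree $k$ lies in odd degrees.

The rational sphere $S^k_{\mathbb Q}$ is $K(\mathbb Q,k)$ for odd $k$, and the homotopy fibre of the squaring map for even $k$. It is also a telescope of self-maps of $S^k$. Since $M$ is compact, a nonzero multiple of $x$ is pulled back along a smooth map $M\to S^k$.

Some component $W$ of a regular fibre is nonzero in $H_{d-k}(M;\mathbb Q)$. It is a closed connected oriented submanifold with trivial normal bundle. Its complement is connected, even when $k=1$, since its homology class is nonzero. Exclude the finitely many primes that divide $[W]$ modulo torsion.

Choose the basis of $H_{<d/2}(M;\Lambda)$ so that $[W]$ belongs to the dual basis. Exchange the roles in this one dual pair, adjusting a sign if needed, so that $[W]$ becomes an $\alpha$. There are now $\alpha$'s of positive dimension of both parities.

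Every other $\alpha$ has dimension at most $k$ and intersection number zero with $W$. Since $H_i(M,M\setminus W;R)\cong H_{i-k}(W;R)$ and $W$ is connected, these classes have representatives outside a tubular neighbourhood of $W$. General position makes any number of such representatives disjoint. Represent $[W]$ by parallel copies of $W$.

This gives a test cycle $z$. Let $P$ be the component of $M\setminus|z|$ that meets the exterior of the tubular neighbourhood. It contains $r$ further disjoint representatives of an $\alpha$ of each parity. When $k=1$, place the further copies of $W$ to one side of those in $z$.

**Conclusion in both cases.** For each chosen family $a_1,\dots,a_r$, take representatives $b_1,\dots,b_r$ of the dual class $\beta$ in general position. Each $|a_i|\cap|b_j|$ is finite, and (b) holds because $\dim a_i>0$.

The $b_j$ have positive codimension, so no point lies on more than $d$ of them. A configuration of $s$ points therefore meets at most $ds<r$ of them, which proves (c). We have the nets required by Proposition 2. They remain nets if we add stationary points away from them.

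Fix $q>(r-1)^2$ and $n\ge s+2q$. For every $N\ge e$, Propositions 2 and 3 give classes
$$\theta_1,\dots,\theta_K\in H_*(F_n(M);\mathbb Z/p^N)$$
that are killed by $E$, and whose reductions modulo $m$ are sent by $\Phi$ to a basis. Neither $E$ nor $\Phi$ depends on $N$.

The sets of such tuples are finite and nonempty, and they form an inverse system. So there is such a tuple in
$$\varprojlim_N H_*(F_n(M);\mathbb Z/p^N)=H_*(F_n(M);\mathbb Z)\otimes\mathbb Z_p .$$
The $p$-primary torsion of $H_*(F_n(M);\mathbb Z)$ therefore surjects onto $(\mathbb Z/p^e)^K$. Since $e$ and $K$ can be arbitrarily large, the theorem follows. ∎

## 8. Orbit configuration spaces and remaining cases

For a finite group $G$ acting smoothly on a manifold $M$, not necessarily freely, let $F_G(M,n)$ be the space of $n$-tuples of points lying in distinct orbits.

**Corollary D.** *If $M/G$ is homeomorphic to a surface as in Theorem A, then every finite abelian group of order prime to $|G|$ embeds in $H_*(F_G(M,n);\mathbb Z)$ for all large $n$. If $M/G$ is homeomorphic to a manifold as in Theorem C, the same holds for finite abelian $p$-groups, for each prime $p\nmid|G|$ allowed there.*

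*Proof.* We have $F_G(M,n)/G^n=F_n(M/G)$. By the transfer for finite group actions [5, Chapter III], the homology of the quotient with coefficients in $\mathbb Z[1/|G|]$ is a direct summand of that of $F_G(M,n)$. ∎

For example, take a product of $\ell$ cyclic $k$-fold branched covers of closed surfaces of positive genus, with each branch point totally ramified. The action of $(\mathbb Z/k)^\ell$ is locally modelled on the standard action on $\mathbb C^\ell$. The orbit configuration spaces of that local model have free cohomology [6]. The global ones have $p$-torsion of every exponent for every odd prime $p\nmid k$.

**Rational homology spheres.** If $M$ is a rational homology sphere, a degree-one map $M\to S^d$ is a homology equivalence over $\mathbb Z[1/D]$ for some integer $D$. By the Künneth theorem and Mayer–Vietoris, so is the induced map of pairs $(M^n,\Delta)\to((S^d)^n,\Delta)$. By duality and [10], only primes dividing $2D$ occur in the torsion of $H_*(F_n(M);\mathbb Z)$.

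Thus the conclusion of Theorem C fails for total Betti number two. We have not decided it in general for total Betti numbers three and four. Nor do our constructions decide whether ordered configuration spaces of planar graphs can have torsion.

## References

1. B. H. An, *Torsion of every finite order in the homology of graph braid groups*, arXiv:2610.04305.
2. V. I. Arnold, *The cohomology ring of the colored braid group*, Mat. Zametki 5 (1969).
3. A. Bianchi and A. Stavrou, *Homology of configuration spaces of surfaces modulo an odd prime*, J. Reine Angew. Math. 813 (2024).
4. A. Björner, L. Lovász, S. Vrećica and R. Živaljević, *Chessboard complexes and matching complexes*, J. London Math. Soc. 49 (1994).
5. G. Bredon, *Introduction to Compact Transformation Groups*, Academic Press, 1972.
6. J. Chen, *Orbit configuration space of standard action and cellular methods of poset*, arXiv:2110.13574.
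7. S. Chettih and D. Lütgehetmann, *The homology of configuration spaces of trees with loops*, Algebr. Geom. Topol. 18 (2018).
8. F. Cohen, T. Lada and J. P. May, *The Homology of Iterated Loop Spaces*, Lecture Notes in Math. 533, Springer, 1976.
9. E. Fadell and L. Neuwirth, *Configuration spaces*, Math. Scand. 10 (1962).
10. E. M. Feichtner and G. M. Ziegler, *The integral cohomology algebras of ordered configuration spaces of spheres*, Doc. Math. 5 (2000).
11. L. Hainaut, B. Knudsen and N. Wawrykow, *Representation asymptotics in the homology of pure graph braid groups*, preprint, 2025.
12. N. Idrissi and V. Roca i Lucio, *Odd-primary torsion in the homology of unordered configurations on the torus*, arXiv:2607.23459.
13. I. Kriz, *On the rational homotopy type of configuration spaces*, Ann. of Math. 139 (1994).
14. P. Orlik and L. Solomon, *Combinatorics and topology of complements of hyperplanes*, Invent. Math. 56 (1980).
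15. J. Shareshian and M. Wachs, *Torsion in the matching complex and chessboard complex*, Adv. Math. 212 (2007).
16. B. Totaro, *Configuration spaces of algebraic varieties*, Topology 35 (1996).
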